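\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation and conventions}
\numberwithin{equation}{section}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fd}{\mathfrak{d}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\PGL}{PGL}

\title[Non-rigidity of iterated moduli spaces]{Non-rigidity of the iterated moduli spaces of surfaces}
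\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every connected projective scheme of dimension at most two over $\overline{\mathbb Q}$ is a connected component of the moduli space of surfaces of general type. It follows that Kapranov's geometric syzygy principle fails for surfaces, even if any fixed number of further steps is allowed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X_0$ be a smooth variety of dimension $d$, and let $X_{i+1}$ be the moduli space of deformations of $X_i$. Viewing each step as a non-abelian $H^1$, Kapranov \cite{Kap} predicted that $X_d$ has no infinitesimal deformations. We follow the account of this \emph{geometric syzygy principle} in \cite[Section 1]{Hac}. For $d=1$ it is Hacking's theorem that $\overline{\cM}_{g,n}$ is rigid \cite{Hac}. Okawa and Sano \cite{OS} went on to show that, outside finitely many $(g,n)$, this stack does not even deform noncommutatively.

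For $d=2$ the first step is not expected to be rigid, and \cite{Hac} contains a non-rigid moduli space of surfaces with boundary. The principle asserts that the second step is rigid. As far as we know, this case has remained open. The assertion is informal, since a moduli space of surfaces may be singular or non-compact, and it is then unclear what the next step should be. The goal of this paper is to disprove it by examples in which no such ambiguity arises.

We work over $\kk=\overline{\mathbb Q}$. A \emph{canonical surface} is a connected projective surface with ample canonical class and at most rational double points. Let $\cM$ be the moduli stack of canonical surfaces. Its coarse space is Gieseker's moduli space of surfaces of general type. Let $\overline{\cM}\supset\cM$ be the stack of stable surfaces of Koll\'ar, Shepherd-Barron and Alexeev.

\begin{theorem}[Main Theorem]\label{thm:main}
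Let $Y$ be a connected projective scheme over $\kk$ with $\dim Y\le 2$, let $Y_0\subset Y(\kk)$ be a finite set, and put $G=(\mathbb Z/2)^7$. There is a flat family $\cX\to Y$ of canonical surfaces, with a fibrewise action of $G$, such that
\begin{enumerate}
\item the fibres over $Y_0$ are smooth;
\item the classifying morphism $Y\times BG\to\cM$ is an isomorphism onto a connected component of $\cM$, which is also a connected component of $\overline{\cM}$.
\end{enumerate}
In particular $Y$, with its scheme structure, is a connected component of the moduli space of surfaces of general type.
\end{theorem}

By \emph{the moduli space of} a canonical surface $X$ we mean the connected component of Gieseker's space containing $X$. A smooth fibre of $\cX\to Y$ is again a projective surface over $\kk$, so the theorem can be applied to it. Repeating this gives the following.

\begin{corollary}\label{cor:kapranov}
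Let $r\ge1$, and let $X_r$ be any connected projective scheme of dimension at most two over $\kk$. There are smooth projective surfaces $X_0,\dots,X_{r-1}$ with ample canonical class such that $X_{i+1}$ is the moduli space of $X_i$ for all $i<r$. If $\dim X_r>0$, then none of $X_0,\dots,X_{r-1}$ is rigid. For $r=3$ this contradicts Kapranov's principle in dimension two.
\end{corollary}

\begin{remark}
\begin{enumerate}[(1)]
\item The components in Corollary \ref{cor:kapranov} are already proper, so no compactification has to be chosen. Using stacks instead of coarse spaces does not help either, since a smooth $Y$ and $Y\times BG$ have the same first order deformations.
\item Every component of the complex moduli space is defined over $\overline{\mathbb Q}$ and is quasi-projective. Hence Theorem \ref{thm:main} determines exactly which schemes of dimension at most two occur as proper connected components. They include $\PP^1$, $\PP^2$, and all curves, K3 surfaces and abelian surfaces over $\kk$. Singular fibres cannot be avoided, as smooth families over $\PP^1$ are isotrivial \cite{Mig}.
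\item The category of quasi-coherent sheaves on $Y\times BG$ is a product of $|G|$ copies of that on $Y$. So the noncommutative rigidity of \cite{OS} has no analogue for surfaces, even among rigid components. For $Y=\PP^2$ the component is rigid, while its second Hochschild cohomology has dimension $10|G|$.
\end{enumerate}
\end{remark}

The closest earlier result known to us is Vakil's Murphy's law \cite{Vak}: every singularity of finite type over $\mathbb Z$ occurs on the moduli space of surfaces, up to a smooth factor. B\"ohning, Graf von Bothmer and Pignatelli \cite{BBP} realized $\Spec\mathbb C[x]/(x^2)$ exactly as the Kuranishi space of a surface with ample canonical class. These statements are local. We take from them the idea of using abelian covers of the plane branched along lines. It goes back to Hirzebruch \cite{Hir} and rests on the work of Pardini, Fantechi and Manetti \cite{Par,FP,Man}. We also use von Staudt's constructions, as in Mn\"ev's universality theorem \cite{Mne}.

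Let us describe the proof. In \cite{Vak,BBP} the moduli come from moving the lines. Realization spaces of line arrangements are affine, so this cannot give a proper component of positive dimension. Our lines do not move. The moduli come from a single further branch curve
\[
z(x)^3+y^3\,b(x,y)=0,
\]
which has triple points along the divisor $\{z=0\}$ on the line $\{y=0\}$. Base points impose arbitrary linear conditions on $z^3$, and hence arbitrary cubic equations on $z$. When roots of $z$ collide, the blown-up surface only acquires singularities of type $A$. This is the content of Section \ref{sec:curves}.

The lines serve to hold the base points in place. They have to be rigid, and yet in general position with respect to every member of the family of curves. In Section \ref{sec:lines} we achieve both by specializing the free parameters of a generic construction to roots of unity. Laurent's theorem on torsion points shows that this creates no unwanted incidence.

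The surfaces are constructed in Section \ref{sec:surfaces}. In Section \ref{sec:proof} we compute the deformations of every fibre, including the singular ones, and the isomorphisms between fibres.

\begin{notation}
Points are $\kk$-points. \emph{General} means in a suitable dense open set, which may depend on earlier choices. We often use the following dimension count: if, for each point of a variety $Z$, a condition on some parameters has codimension at least $c$, then for general parameters it holds on a subset of $Z$ of dimension at most $\dim Z-c$. We write $P_d=H^0(\PP^1,\cO(d))$ for the polynomials of degree at most $d$; their roots are counted on $\PP^1$. Characters of $G$ take values in $\FF_2$. A divisor and its pullback are denoted by the same symbol. The letter $A$ denotes a local Artin $\kk$-algebra.
\end{notation}

\section{Preliminaries}

\subsection{Recap of the moduli of surfaces}
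The stack $\overline{\cM}$ is a separated Deligne--Mumford stack, locally of finite type, and $\cM$ is open in it \cite{Kol}. The coarse space of $\cM$ is a disjoint union of quasi-projective schemes \cite{Gie}. A canonical surface $X$ has no infinitesimal automorphisms. Its deformation functor is therefore prorepresentable, with tangent space $T^1_X=\Ext^1(\mathbb L_X,\cO_X)$.

\subsection{Abelian covers}\label{subsec:covers}
We recall the construction of \cite{Par}. Let $T$ be a flat family of normal surfaces, with relative effective Cartier divisors $B_g$ for $g\in G\setminus\{0\}$. We call $g$ the \emph{colour} of $B_g$, and put
\[
B=\sum_gB_g,\qquad B_\chi=\sum_{\chi(g)=1}B_g .
\]
Suppose that square roots $L_i$ of $\cO(B_{\chi_i})$ are given for a basis $\chi_1,\dots,\chi_7$ of the characters. For $\chi=\sum_{i\in I}\chi_i$ put
\[
L_\chi=\sum_{i\in I}L_i-\sum_g\Big\lfloor\tfrac12\#\{i\in I:\chi_i(g)=1\}\Big\rfloor B_g ,
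\]
so that $2L_\chi\sim B_\chi$. Then $\bigoplus_\chi L_\chi^{-1}$ is an algebra, and it defines a flat $G$-cover $\pi\colon X\to T$.

Assume that the colours passing through any one point are linearly independent. Then $X$ is \'etale locally a disjoint union of copies of $\{w_i^2=b_i\}$, where the $b_i$ are local equations of the $B_g$ through the point. Let $T$ now be a single projective surface with hypersurface singularities, and let $B$ be reduced. We use the following facts.
\begin{enumerate}[(C1)]
\item $X$ is a normal local complete intersection, and $K_X=\pi^*(K_T+\frac12B)$. It is smooth where $T$ and the $B_g$ are smooth and the $B_g$ cross normally.
\item Over a smooth point of $T$ at which $B$ has at most a simple (ADE) singularity, $X$ has at most rational double points. Indeed $(T,\frac12B)$ is klt there, so $X$ is klt \cite[Proposition 5.20]{KM} and Gorenstein. A reduced germ of multiplicity at most $3$ whose tangent cone is not a triple line is simple. So is the union of an ordinary cusp and a smooth branch.
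\item A $G$-equivariant deformation $X_A$ gives a deformation $X_A/G$ of $T$, and deformations of the $B_g$, obtained by lifting the $w_i$ to eigenfunctions. If $H^1(\cO_T)=0$, these data determine $X_A$, because the $L_i$ lift uniquely and units of $A$ are squares.
\end{enumerate}

\subsection{Blowing up a divisor on a curve}\label{subsec:blowup}
Let $Z=\{y=z(x)=0\}$ be a finite subscheme of a smooth surface $S$. Its blowup $\rho\colon S'\to S$ is covered by the charts
\[
\{ty=z(x)\},\qquad\{y=uz(x)\},\qquad u=1/t .
\]
It has an $A_{\mu-1}$ singularity at $t=0$ over a root of multiplicity $\mu\geq2$, and is smooth elsewhere. The construction is flat in families of such $Z$. The exceptional Cartier divisor $E$ is a $\PP^1$-bundle over $Z$. We have $K_{S'}=K_S+E$ and $E^2=-\operatorname{length}Z$, and $E\cdot F_a=-1$ for the reduced fibre $F_a$ over a root $a$. Moreover $R\rho_*\cO(E)=\cO_S$, and $R\rho_*\cO(-jE)=I_Z^j$ for $j\ge0$.

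\section{A family of curves on $\PP^1\times\PP^1$}\label{sec:curves}

\subsection{Cubes of polynomials}
Using a high even power of an ample line bundle, embed $Y$ in the space $\PP(V)$ of lines in a vector space $V$, so that $Y$ is cut out by cubics and $\cO_Y(1)$ is a square. Let $U\subset\Sym^3V$ be the annihilator of these cubics. Then, as schemes,
\[
Y=\{[v]: v^3\in U\}.
\]
Let $d$ be a large even integer, and let $\iota\colon V\to P_d$ be a general linear map. Extend it multiplicatively to $\Sym V$, and write $z_v=\iota(v)$.

\begin{lemma}\label{lem:cubes}
\begin{enumerate}
\item The pairs $([v],a)\in Y\times\PP^1$ such that $z_v$ vanishes to order at least $\mu$ at $a$ form a set of dimension at most $3-\mu$.
\item Let $[v]\in Y$ and $F\in\Sym^jV$, where $1\le j\le3$. If $\iota(F)$ vanishes at all but at most six of the distinct roots of $z_v$, then $v$ divides $F$.
\item The map $\iota$ is injective on $\Sym^3V$. If $z_A\in P_d\otimes A$ lifts $z_v$ with $[v]\in Y$, and $z_A^3\in\iota(U)\otimes A$, then $z_A=\iota(v_A)$ for an $A$-point $[v_A]$ of $Y$.
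\end{enumerate}
\end{lemma}

\begin{proof}
(1) is a dimension count. It shows that each $z_v$ has at least $d/3$ distinct roots.

For (2), fix $v$ and $F$ with $v\nmid F$, and complete $v$ to a basis of $V$. Given $z_v$, the values of the other basis vectors at its distinct roots are independent parameters, and $F$ modulo $v$ is a nonzero polynomial in these basis vectors. So, among the $\iota$ satisfying (1), the bad ones have codimension at least $d/3-6$. The number of parameters for $(v,F)$ does not depend on $d$, and (2) follows.

If $\iota(F)=0$ with $F\in\Sym^3V$, three applications of (2) give $F\in\kk v^3$, so $F=0$. For the last assertion it now suffices to show $z_A\in\iota(V)\otimes A$. By induction on the length of $A$, write $z_A=\iota(v_A)+\epsilon z'$ with $\epsilon\neq0$ in the socle of $A$. Cubing gives $z_v^2z'\in\iota(\Sym^3V)$. Two applications of (2) give $z'\in\iota(V)$.
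\end{proof}

Put $e=3d$, and identify $U$ with its image in $P_e$. Choose general points $x_0,\dots,x_{e+1}\in\mathbb A^1$, and put $\Pi=\prod(x-x_i)$ and $\lambda_i=1/\Pi'(x_i)$. A vector $(c_i)$ is the vector of values at the $x_i$ of an element of $P_e$ if and only if $\sum\lambda_ic_i=0$. Define
\[
J=\Big\{w\in\kk^{e+2}:\sum_i\lambda_if(x_i)w_i=0\text{ for all }f\in U\Big\}.
\]
It contains $(1,\dots,1)$. For $f\in U$ and $w\in J$, let $f\star w\in P_e$ be the polynomial with values $f(x_i)w_i$.

\begin{lemma}\label{lem:jets}
Let $[v]\in Y$ and $f=z_v^3$, and let $\fd$ be an effective divisor of degree at most $6$ on $\PP^1$. Every section of $\cO(e)|_\fd$ that vanishes at those $x_i\in\fd$ with $f(x_i)=0$ is the restriction of $f\star w$ for some $w\in J$.
\end{lemma}

\begin{proof}
Every linear functional on $H^0(\cO(e)|_\fd)$ has the form
\[
\theta(p)=\sum_{a\in\fd}\Res_a\frac{Rp\,dx}{\Pi}+\sum_{x_i\in\fd}\gamma_ip(x_i)
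=-\sum_{x_i\notin\fd}\lambda_iR(x_i)p(x_i)+\sum_{x_i\in\fd}\gamma_ip(x_i)
\]
for $p\in P_e$, where $R\in H^0(\cO(\fd))$ and $\gamma_i\in\kk$. The second equality is the residue theorem. Suppose that $\theta$ kills every $f\star w$. By the definition of $J$ there is $f_1\in U$ with
\[
f_1(x_i)=-R(x_i)f(x_i)\quad(x_i\notin\fd),\qquad
\lambda_if_1(x_i)=\gamma_if(x_i)\quad(x_i\in\fd).
\]
The rational functions $f_1+Rf$ form a family of dimension bounded independently of $d$. Since $d$ is large and the $x_i$ are general, no nonzero member vanishes at $e-4$ of them. Hence $f_1=-Rz_v^3$. Three applications of Lemma \ref{lem:cubes}(2) show that $R$ is constant. Then
\[
\theta(p)=\sum_{x_i\in\fd}(\gamma_i+\lambda_iR)p(x_i),
\qquad(\gamma_i+\lambda_iR)f(x_i)=0 .
\]
So $\theta$ is a combination of evaluations at points $x_i\in\fd$ where $f$ vanishes.
\end{proof}

\subsection{The curves}
Let $Q=\PP^1\times\PP^1$, with coordinates $(x,y)$, and let $\Gamma=\{y=0\}$. Fix an even integer $m\ge\max(6,\dim J)$. Choose a general element $\psi=(\psi_i(y))_i$ of $J\otimes P_m$. For $f\in U$ put
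\[
b_f=f\star\psi\in H^0(Q,\cO(e,m)),\qquad s_f=f(x)+y^3b_f(x,y)\in H^0(Q,\cO(e,m+3)).
\]
Then $s_f(x_i,y)=f(x_i)\varphi_i(y)$, where $\varphi_i=1+y^3\psi_i$. Each $\psi_i$ is a general polynomial, so $\varphi_i$ has $m+3$ simple roots, none equal to $0$ or $\infty$. Put
\[
\Sigma_0=\{(x_i,y):\varphi_i(y)=0\}.
\]
This set has even cardinality $(e+2)(m+3)$. For $\eta=[v]\in Y$ and $f=z_v^3$, put
\[
b_\eta=b_f,\qquad C_\eta=\{s_f=0\},\qquad Z_\eta=\{y=z_v=0\}\subset\Gamma .
\]
The curve $C_\eta$ contains the line $x=x_i$ exactly when $z_v(x_i)=0$.

\begin{proposition}\label{prop:curves}
The sections of $\cO(e,m+3)$ vanishing on $\Sigma_0$ are exactly the $s_f$ with $f\in U$. Moreover there is a finite set $\Theta_0\subset\Gamma$ such that the following hold for all $\eta=[v]\in Y$.
\begin{enumerate}
\item Outside $\Gamma$, each singular point of $C_\eta$ is a node, an ordinary cusp, or the union of a line $x=x_i$ and another smooth branch. As $\eta$ varies, these points sweep out a set of dimension at most one, which does not contain $(\infty,\infty)$. At a point of $\Sigma_0$ only the last type occurs.
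\item The only possible components of $C_\eta$ of bidegree at most $(1,1)$ are the lines $x=x_i$.
\item Let $a$ be a root of $z_v$ of multiplicity $\mu$, and expand $b_\eta=b_0+b_1x+b_2y+\cdots$ in local coordinates centred at $(a,0)$. One of the following holds:
\begin{enumerate}[(i)]
\item $b_0\neq0$;
\item $\mu=1$, $b_0=0$ and $b_2\ne0$;
\item $(a,0)\in\Theta_0$, $b_0=0$ and $b_1\ne0$;
\item $(a,0)\in\Theta_0$, $\mu=1$ and $b_\eta=xb'$, with $b'(0)=0$ and $\partial_yb'(0)\ne0$.
\end{enumerate}
\item Case \textup{(i)} holds for at least one root of $z_v$.
\item If $\eta\in Y_0$, then all roots of $z_v$ are simple and in case \textup{(i)}. Also $C_\eta$ is smooth outside $\Gamma$ and misses $(\infty,\infty)$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $s$ vanishes on $\Sigma_0$, then $s(x_i,y)=c_i\varphi_i$ with $\sum\lambda_ic_i\varphi_i=0$. Hence $\sum\lambda_ic_i\psi_i=0$. The coefficient vectors of $\psi$ span $J$, so $c_i=f(x_i)$ for some $f\in U$, and $s=s_f$.

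The other assertions are dimension counts with $\psi$ as the parameter. By Lemma \ref{lem:jets}, for fixed $\eta$ the $5$-jet of $b_\eta$ at any point is arbitrary, except that $b_\eta$ vanishes along the lines $x=x_i$ with $z_v(x_i)=0$. The same is true of its values at three points of $\Gamma$. Outside $\Gamma$ the statement on jets carries over to $s_f$. By Lemma \ref{lem:cubes}(1), the $\eta$ for which $z_v$ vanishes to order at least $\mu$ at $x_i$ form a set of dimension at most $2-\mu$.

(1) We have $\dim(Y\times Q)\le4$. Being singular at a given point is $3$ conditions, and being worse than a cusp is at least $5$. The pairs consisting of $\eta$ and a point on a line $x=x_i$ contained in $C_\eta$ form a set of dimension at most $2$. For the residual curve, being singular at the point is $3$ conditions, and so is having contact of order at least $3$ with the line. Finally, if $z_v(x_i)\ne0$, then $C_\eta$ meets $x=x_i$ transversally.

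(2) The pairs consisting of $\eta$ and an irreducible curve of bidegree at most $(1,1)$ form a set of dimension at most $5$. Containing such a curve, other than $\Gamma$ and the lines $x=x_i$, is at least $6$ conditions. The curve $\Gamma$ is never a component.

(3) Suppose $a\ne x_i$ for all $i$. If $\mu=1$, the pairs $(\eta,a)$ have dimension at most $2$. So $b_0=b_2=0$ occurs finitely often, and never together with $b_1=0$. If $\mu\ge2$, they have dimension at most $1$. So $b_0=0$ occurs finitely often, and never together with $b_1=0$.

Now suppose $a=x_i$, so that $b_\eta=xb'$. Then $b'(0)=0$ occurs only for $\mu=1$, and never together with $\partial_yb'(0)=0$. We let $\Theta_0$ consist of the points $(x_i,0)$ and the finitely many points found above.

(4) As the $x_i$ are general and $\dim Y\le2$, at most two of them are roots of $z_v$. Vanishing of $b_\eta$ at three other roots is $3$ conditions, so it does not occur.

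(5) is the same count for finitely many fixed $\eta$.
\end{proof}

\section{Rigid line arrangements in general position}\label{sec:lines}

A \emph{configuration} is a finite set of points and lines in $\PP^2$. It is \emph{rigid} if every first order deformation preserving its incidences is induced by $\PGL_3$. By induction on the length, every deformation over an Artin ring is then induced by $\PGL_3$ as well. The \emph{pencil} of a point is the set of lines through it.

\begin{proposition}\label{prop:lines}
Let $\Sigma_0\subset\Sigma\subset\PP^2$ be finite sets, with $|\Sigma_0|$ even. Let $\Theta\subsetneq\PP^2$ and $\Theta^*\subsetneq(\PP^2)^*$ be closed, and assume that $\Theta^*$ does not contain the pencil of any point of $\Sigma$. There is a constant $c_0$ with the following property. For every large $M$ there are a finite set of lines $\cA$, a finite set of \emph{marked points} $\Xi\supset\Sigma$, an element $\delta\in G$ and colours $g(\ell)\in G$ for $\ell\in\cA$ such that the following hold. Here $m_p$ is the number of lines through $p$, and a \emph{node} is a point with $m_p=2$.
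\begin{enumerate}
\item $\Xi=\{p:m_p\ge3\}$. No line of $\cA$ lies in $\Theta^*$ or is contained in $\Theta$. No node and no point of $\Xi\setminus\Sigma$ lies on $\Theta$.
\item The configuration $(\Xi,\cA)$ is rigid.
\item We have $\sum_\ell g(\ell)=0$. The sum $\sum_{\ell\ni p}g(\ell)$ is $\delta$ for $p\in\Sigma_0$, and $0$ for $p\in\Xi\setminus\Sigma_0$. Each $g(\ell)$ is linearly independent of $\delta$. If $\ell$ and $\ell'$ meet at a node, then $g(\ell),g(\ell'),\delta$ are linearly independent.
\item Let $S$ be the blowup of $\PP^2$ in $\Xi$, and let $H$ be the class of a line. For each $\chi\ne0$ there is a sum $W_\chi$ of strict transforms of distinct lines with $\chi(g(\ell))=1$ such that $W_\chi-MH$ is nef.
\item All $p\in\Xi$ satisfy $m_p\le\frac13|\cA|-M$, and $\sum_{p\in\Xi}(m_p-2)^2\le\frac49|\cA|^2$. There are ten points outside $\Sigma$ with $m_p\ge M$, and no nontrivial element of $\PGL_3$ permutes them. All other points have $m_p\le c_0$.
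\end{enumerate}
\end{proposition}

\subsection{Torsion points}
Let $\TT=\mathbb G_m^2\subset\PP^2$ be the standard torus. A \emph{torsion line} is a line $x=\zeta$, $y=\zeta$ or $x=\zeta y$, where $\zeta$ is a root of unity. Laurent's theorem \cite{Lau} says that the torsion points of a closed subset of a torus lie in finitely many cosets of subtori contained in that subset.

\begin{lemma}\label{lem:torsion}
Let $\Phi\subsetneq(\PP^2)^r\times\PP^2$ and $\Phi^*\subsetneq(\PP^2)^r\times(\PP^2)^*$ be closed and $\PGL_3$-invariant. There is a dense open set $\Omega\subset\TT^r$ such that, for every torsion point $q=(q_1,\dots,q_r)\in\Omega$,
\begin{enumerate}
\item every torsion point of $\TT$ in the fibre $\Phi_q$ is one of the $q_i$;
\item every torsion line in the fibre $\Phi^*_q$ passes through one of the $q_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work over $\mathbb C$ and write $q_i=(x_i,y_i)$ in this proof.

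(1) By Laurent's theorem it suffices to show that a coset $\Upsilon\subset\Phi\cap(\TT^r\times\TT)$ which dominates $\TT^r$ is the graph of one of the projections $q\mapsto q_i$. The map $\Upsilon\to\TT^r$ is surjective and open.

We claim that if $q\in\TT^r$ consists of points of a line $\Lambda$, then $\Upsilon_q\subset\Lambda$. By openness we may assume that $(\Lambda,q)$ is general among such data. Then $q=g(q^0)$, where $\Phi_{q^0}\ne\PP^2$ and $g$ is the projection onto $\Lambda$ from a point outside $\Phi_{q^0}$. Write $g$ as a limit of projective transformations $g_\epsilon$. By openness, every point of $\Upsilon_q$ is a limit of points of $\Phi_{g_\epsilon q^0}=g_\epsilon\Phi_{q^0}$. Since $\Phi_{q^0}$ is compact and misses the centre of $g$, such limits lie on $\Lambda$. This proves the claim.

The fibre over $(s,\dots,s)$ thus lies on every line through $s$, so it is $\{s\}$. Hence $\Upsilon$ is the graph of a monomial map $(u_1,u_2)\colon\TT^r\to\TT$ sending $(s,\dots,s)$ to $s$.

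Now take $\Lambda=\{x+y=1\}$. On $(\Lambda\cap\TT)^r$ we have $u_1+u_2=1$, so $u_1$ is a morphism $(\PP^1\setminus\{0,1,\infty\})^r\to\PP^1\setminus\{0,1,\infty\}$. By Riemann--Hurwitz, a nonconstant self-map of $\PP^1\setminus\{0,1,\infty\}$ is one of its six automorphisms. So $u_1$ depends on a single variable $x_i$, and restriction to the diagonal gives $u_1=x_i$ and $u_2=1-x_i$. The functions $x_j$ and $1-x_j$ are multiplicatively independent. Hence $(u_1,u_2)=(x_i,y_i)$ on all of $\TT^r$.

(2) By symmetry we consider only the lines $x=\xi$. The set of $(q,\xi)\in\mathbb A^{2r}\times\mathbb A^1$ with $\{x=\xi\}\in\Phi^*_q$ is closed, and it is a proper subset because $\Phi^*$ is proper and invariant. It is preserved by translations of $\mathbb A^2$. A coset contained in it and dominating $\TT^r$ is dense in an irreducible component, and this component is preserved by translations too. On the coset we have a relation $\xi^j=c\prod x_i^{a_i}y_i^{b_i}$ with $j>0$. Therefore
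\[
(\xi+t)^j=c\prod(x_i+t)^{a_i}y_i^{b_i}
\]
identically in $t$. Comparing zeros gives $\xi=x_i$ for some $i$. We conclude by Laurent's theorem again.
\end{proof}

\subsection{Proof of Proposition \ref{prop:lines}}
Add to $\Theta$ the finitely many points whose pencil lies in $\Theta^*$. Add to $\Theta^*$ the finitely many lines contained in $\Theta$. Add to $\Sigma$ four general points $\sigma_1,\dots,\sigma_4$.

Call a configuration \emph{admissible} if none of its lines lies in $\Theta^*$, and none of its points or intersection points outside $\Sigma$ lies on $\Theta$. Admissibility is preserved by adding any of the following:
\begin{itemize}
\item a general point on one of its lines;
\item a general line through one of its points;
\item a general point, together with the lines joining it to some of the points already present.
\end{itemize}

\smallskip\noindent\emph{Step 1: a rigid configuration $\cC_0\supset\Sigma$, none of whose lines is contained in $\Theta$.}
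Choose general affine coordinates. Start with the standard projective frame and the points $(\xi,0)$, where $\xi$ runs over the coordinates of the points of $\Sigma$. Von Staudt's constructions recover the points of $\Sigma$ from these, and they produce $(\xi+\xi',0)$ and $(\xi\xi',0)$ from $(\xi,0)$ and $(\xi',0)$. Each step joins two distinct points or intersects two distinct lines, so the constructions remain valid over the dual numbers. They only use lines through the origin or through the points at infinity of slopes $0,-1,\infty$. These four points are not on $\Theta$.

Write the minimal polynomial of each $\xi$ as a difference $P_+-P_-$ of polynomials with coefficients in $\mathbb N$. Include the constructions of both $(P_+(\xi),0)$ and $(P_-(\xi),0)$, which are the same point. A first order deformation fixing the frame preserves this coincidence. As $\xi$ is a simple root, the deformation fixes $(\xi,0)$, and hence everything.

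\smallskip\noindent\emph{Step 2: the core.}
The configuration $\cC_0$ need not be admissible, so we use a translate of it. Start from $\Sigma$. Add a general point $o$ with the lines $o\sigma$ for $\sigma\in\Sigma$. Add a general point $c$ with the lines $co$ and $c\sigma$. Add a general line $\lambda$ through $c$, and two general points $a,a'$ on $\lambda$.

Let $\cC_1$ consist of $\cC_0$, the point $o$ and the lines $o\sigma$. Let $h$ be a general translation of the affine plane $\PP^2\setminus\lambda$ in the direction $c$. Add $h(\cC_1)$, and put $o'=h(o)$.

The result is admissible. Indeed, $h$ moves a point or intersection point $p$ of $\cC_1$ to a general point of the line $pc$, and this line is not contained in $\Theta$. It moves a line $\ell$ of $\cC_1$ to a general line through $\ell\cap\lambda$, and this point is not on $\Theta$. The parameters amount to a general quadruple $(a,a',o,o')$.

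Count all intersection points as points of the configuration. Consider a first order deformation fixing $a,a',o,o'$ and the $\sigma_i$. It fixes $\lambda$ and $c$. The lines $o\sigma$ and $o'h(\sigma)$ meet on $\lambda$, and $c,\sigma,h(\sigma)$ are collinear. So the deformation fixes $\sigma$ if and only if it fixes $h(\sigma)$. It therefore fixes the $h(\sigma_i)$, then $h(\cC_0)$ by rigidity, then $\Sigma$, and so the whole configuration.

Carry out this step a second time, with an independent general quadruple. We call the admissible union the \emph{core}, and let $\Xi_0$ be the set of all its points and intersection points. Exchanging the two quadruples preserves the incidence pattern and fixes no line. Hence the core has an even number of lines and an even number of incidences.

\smallskip\noindent\emph{Step 3: the web.}
Let $N$ be a large multiple of $16$. Add $N$ general points, called \emph{free}. If necessary add one more general point, so that the resulting set $\Xi_1\supset\Xi_0$ has even cardinality. Add seven general points $O_j$, indexed by $j\in\FF_2^3\setminus\{0\}$, and join each of them to every point of $\Xi_1$. The configuration stays admissible. Each new line contains exactly two points of $\Xi_1\cup\{O_j\}$, and all other new intersection points are nodes.

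Write $G=G_0\oplus\FF_2^3$, where $G_0$ has basis $\delta,g_0,g_1,g_2$. Give all core lines the colour $g_0$. For $p\in\Xi_1$ let $\delta_p$ be the sum of the colours of the core lines through $p$, plus $\delta$ if $p\in\Sigma_0$. By the parities above, $\sum_p\delta_p=0$. Give $pO_j$ the colour $j+\gamma_{p,j}$, where $\gamma_{p,j}\in G_0$ is defined as follows.
\begin{itemize}
\item If $p$ is not free, $\gamma_{p,j}=\delta_p$ for one fixed index $j$, and $\gamma_{p,j}=0$ for the others.
\item If $p$ is free, $\gamma_{p,j}=\gamma_p$ for four fixed indices $j$, and $\gamma_{p,j}=0$ for the others. Here $\gamma_p$ takes each value in $G_0$ equally often.
\end{itemize}
The seven indices sum to zero. Hence the sums in (3) have the required values at each $p\in\Xi_1$, at each $O_j$, and in total.

For $\chi\ne0$, let $W_\chi$ be the sum of the strict transforms of the lines $pO_j$ with $p$ free and $\chi(g(pO_j))=1$. If $\chi|_{G_0}\neq0$, four of the $O_j$ lie on $N/2$ of these lines. If $\chi|_{G_0}=0$, four of them lie on $N$. Writing $E_p$ for the exceptional curves, we get
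\[
W_\chi=\sum_jn_j(H-E_{O_j})-\sum_{p\text{ free}}r_pE_p,
\]
with $r_p\le7$, and with $n_j\ge N/2$ for four indices $j$. The sum of the corresponding four classes $H-E_{O_j}$ is $2H$ plus the nef class of a pencil of conics. For $\nu=\lceil\sqrt{2N}\rceil$, the ideal sheaf of at most $N$ general points is $\nu$-regular. So $\nu H-\sum_{p\in I}E_p$ is nef for every set $I$ of free points. Hence $W_\chi-(N-7\nu)H$ is nef, which gives (4) for large $N$.

\smallskip\noindent\emph{Step 4: fixing the parameters.}
Let $q=(q_1,\dots,q_r)$ list the $\sigma_i$, the two quadruples, and the general points added in Step 3. A first order deformation that fixes $q$ is trivial. Allow $\Sigma$, $\cC_0$, $\Theta$ and $\Theta^*$ to move together under $\PGL_3$. Then $q$ is a general point of $(\PP^2)^r$, and everything constructed so far is an equivariant rational function of $q$.

Call a point \emph{special} if it is a point or an intersection point of the configuration, or if it lies on both $\Theta$ and one of the lines. There are finitely many. Let $\Phi$ be the closure of the family whose fibre over $q$ is the union of $\Theta$ and the lines. Let $\Phi^*$ be the closure of the family whose fibre is the union of $\Theta^*$ and the pencils of the special points.

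By equivariance, for general $q$ the three coordinate vertices are general with respect to the configuration. So they do not lie on $\Theta$ or on any of the lines. A line joining a vertex to $q_i$ is not in $\Theta^*$, and it contains no special point but $q_i$. Moreover, the vertices and the $O_j$ form ten points that no nontrivial element of $\PGL_3$ permutes.

Torsion points are Zariski dense in $\TT^r$. Choose a torsion point $q$ that satisfies all these open conditions and lies in the set $\Omega$ of Lemma \ref{lem:torsion}. Choose an even $n\ge N$ with $q\in\TT[n]^r$. Add the $3n$ lines
\[
x=\zeta,\qquad y=\zeta,\qquad x=\zeta y\qquad(\zeta^n=1),
\]
with colours $g_1$, $g_2$ and $g_1+g_2$ respectively. These are the lines of the Fermat arrangement. They meet one another only at the three vertices and the points of $\TT[n]$, and we mark all of these. Finally, move $\Sigma$ back to its original position.

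By Lemma \ref{lem:torsion}, the new lines are not in $\Theta^*$ and contain no special points other than the $q_i$. The new marked points lie neither on $\Theta$ nor on old lines. This gives (1), and (4) is unaffected.

The new colours do not change the sums in (3). A node joins two web lines with different centres, or two lines from different groups among the core, the web and the Fermat lines. In each case the two colours and $\delta$ are linearly independent. This gives (3).

For (2) it remains to show that the Fermat arrangement is rigid, as its points include the $q_i$. Normalize a first order deformation so that it fixes the vertices and $(1,1)$. It replaces $\zeta$ by $\zeta(1+\epsilon\alpha_i(\zeta))$ in the $i$-th pencil. The triple points give $\alpha_1(\zeta)-\alpha_2(\zeta')=\alpha_3(\zeta/\zeta')$, with $\alpha_i(1)=0$. So the $\alpha_i$ are all equal to one homomorphism from a finite group to $\kk$, and they vanish.

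For (5), the vertices have $m_p=n$, and the $O_j$ have $m_p=|\Xi_1|+3$. The points of $\Xi_1$ have $m_p\le c_0$ with $c_0$ independent of $N$, and the remaining marked points have $m_p=3$. Thus $\sum(m_p-2)^2\le4n^2+7N^2+O(N)$, while $|\cA|\ge3n+7|\Xi_1|$. For large $N$ this gives (5).\qed

\section{The family of surfaces}\label{sec:surfaces}

\subsection{The construction}
Regard $(x,y)$ as affine coordinates on $\PP^2$ also. Let $o_1$ and $o_2$ be the points at infinity of the vertical and horizontal lines. The blowup of $\PP^2$ in $o_1,o_2$ is the blowup of $Q$ in $(\infty,\infty)$, and the line at infinity $\ell_\infty$ is the exceptional curve over $Q$. We apply Proposition \ref{prop:lines} to the following data.
\begin{itemize}
\item $\Sigma=\Sigma_0\cup\{o_1,o_2\}$.
\item $\Theta$ is the union of $\Gamma$, $\ell_\infty$, the lines $x=x_i$, the closure of the set of singular points in Proposition \ref{prop:curves}(1), and the curves $C_\eta$ with $\eta\in Y_0$, all viewed in $\PP^2$.
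\item $\Theta^*$ contains the pencils of the points of $\Theta_0$ and of $Z_\eta$ for $\eta\in Y_0$, leaving out $(\infty,0)$. It also contains the closure of the set of lines whose strict transform on the blowup of $\Sigma$ is not transversal to that of some $C_\eta$ with $\eta\in Y_0$.
\end{itemize}
By Bertini's theorem, the smallest such $\Theta^*$ contains no pencil of a point of $\Sigma$. We take $M$ large compared with $c_0$, $e$, $m$ and $|G|$.

The surface $S$ dominates $Q$, and $S\to Q$ is an isomorphism near $\Gamma$. No line of $\cA$ passes through the point $(\infty,0)$ on $S$. Blow up $S\times Y$ along the family of the $Z_\eta$. This gives a flat family of surfaces $S_\eta$, with exceptional divisor $E$. On it we have the following relative Cartier divisors, which we call \emph{pieces}:
\begin{itemize}
\item for $\ell\in\cA$, the pullback $B_\ell$ of the strict transform of $\ell$ in $S$, with colour $g(\ell)$;
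\item $\Gamma_\eta=\Gamma-E$ and $D_\eta=C_\eta-\sum_{\sigma\in\Sigma_0}E_\sigma-3E$, both with colour $\delta$.
\end{itemize}
Here $\Gamma$ and $C_\eta$ are pulled back from $Q$, with their full multiplicities. In the two charts of Section \ref{subsec:blowup}, the divisor $D_\eta$ is given by $t^3+b_\eta=0$ and $1+u^3b_\eta=0$, while $\Gamma_\eta$ is $\{u=0\}$. So $\Gamma_\eta$ and $D_\eta$ are disjoint. By Proposition \ref{prop:lines}(3), pieces of the same colour are disjoint, and the colours through any point are linearly independent.

Put $n_0=e+m+4$. The class of $\Gamma_\eta+D_\eta$ on the total space is
\[
n_0H-eE_{o_1}-(m+4)E_{o_2}-\sum_{\sigma\in\Sigma_0}E_\sigma-4E+\cO_Y(3).
\]
The integers $e$ and $m$ are even and $\cO_Y(1)$ is a square. So Proposition \ref{prop:lines}(3) shows that every $B_\chi$ is divisible by $2$. Section \ref{subsec:covers} now gives a flat family $\cX\to Y$ of $G$-covers $\pi\colon X_\eta\to S_\eta$. They are connected, since $L_\chi\cdot H>0$ for $\chi\neq0$.

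\subsection{Singularities}

\begin{proposition}\label{prop:sing}
The branch divisor $B$ on $S_\eta$ is reduced, and $X_\eta$ has at most rational double points. It is smooth for $\eta\in Y_0$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:curves}(1), the curve $C_\eta$ is reduced. It has multiplicity at most $2$ at the points of $\Sigma_0$, and at most $1$ at the other centres of $S\to Q$. By Proposition \ref{prop:curves}(2), it has no component in common with the lines. At most one line passes through a given point of $\Gamma$, and it is transversal to $\Gamma$. Hence $B$ is reduced and $X_\eta$ is normal.

\smallskip\noindent\emph{Step 1: points not lying over $Z_\eta$.}
We check that $B$ has only simple singularities, and apply (C2). First consider points where $S\to Q$ is an isomorphism. At a node of $\cA$, the curve $C_\eta$ is smooth or absent and $\Gamma$ is absent. Elsewhere, at most one line is added to $\Gamma$ or to $C_\eta$. The lines are transversal to each $x=x_i$. So Proposition \ref{prop:curves}(1) gives a simple singularity in every case.

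Next consider a point on an exceptional curve $F$ of $S\to Q$. At most one line passes through it, transversally to $F$. If $C_\eta$ is smooth or absent at the centre, then $B$ is contained in the union of $F$ and two smooth branches transversal to $F$. Otherwise the centre lies in $\Sigma_0$, and $C_\eta$ is there the union of $x=x_i$ and a smooth branch. No line meets the strict transform of $x=x_i$ on $F$, so we reach the same conclusion.

\smallskip\noindent\emph{Step 2: points over a root $a$ of multiplicity $\mu$.}
Centre the coordinate $x$ at $a$. A line through $(a,0)$, if there is one, has a local equation $x+\lambda y+\cdots$. Near $u=0$, the surface $S_\eta$ is smooth with coordinates $(x,u)$, and $B\subset\{xu=0\}$.

Consider the chart $ty=z(x)$, where $D_\eta=\{t^3+b_\eta=0\}$. For $\mu=1$, the piece of a line through $(a,0)$ consists of $F_a$ and a smooth branch transversal to it. For $\mu\geq2$, it coincides with $F_a$ near the points of $F_a$ with $t\neq0$. We follow the cases of Proposition \ref{prop:curves}(3), and use that an isolated hypersurface singularity whose quadratic part has rank at least $2$ is of type $A$.

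(i) Here $D_\eta$ meets $F_a$ transversally at three points with $t\ne0$. So $B$ is simple wherever $S_\eta$ is smooth. Over a singular point of $S_\eta$, the surface $X_\eta$ is locally $ty=z(x)$, where $x$ is replaced by a power series in $y$ and $w^2$ if a line is present. The quadratic part has rank at least $2$.

(ii) Here $S_\eta$ and $D_\eta$ are smooth. So $B$ has at most three smooth branches, and if there are three then two of them are transversal.

(iii) No line is present, and $D_\eta$ meets $F_a$ only at $t=0$. Solve $w^2=t^3+b_\eta$ for $x$, as a power series in $y$ and $w^2-t^3$. The remaining equation $ty=z(x)$ is smooth, or has quadratic part $ty+cy^2+c'w^2$, of rank at least $2$.

(iv) No line is present. We may assume $x=z=ty$. Then $t^3+b_\eta=t(t^2+cy^2+\cdots)$ with $c\ne0$, which is an ordinary triple point.

\smallskip
For $\eta\in Y_0$, the surface $S_\eta$ and all pieces are smooth, and the pieces cross normally. This follows from Proposition \ref{prop:curves}(5) and the choice of $\Theta$ and $\Theta^*$. So $X_\eta$ is smooth by (C1).
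\end{proof}

\subsection{Ampleness}
Call an irreducible curve $C\subset S_\eta$ \emph{exceptional} if $H\cdot C=0$. Put
\begin{equation}\label{eq:KB}
K_B=K_{S_\eta}+\tfrac12B=\kappa H-\sum_{p\in\Xi}a_pE_p-E,
\qquad\kappa=\tfrac12(|\cA|+n_0)-3 .
\end{equation}
Here $a_p=\frac12m_p-1$ for $p\notin\Sigma$. For $p\in\Sigma$, the number $a_p$ is bounded independently of $M$. Proposition \ref{prop:lines}(5) gives, for large $M$,
\begin{equation}\label{eq:numerics}
K_B^2\ge\tfrac12\kappa^2,\qquad\kappa>3,\qquad\kappa>3a_p\quad\text{for all }p\in\Xi.
\end{equation}

\begin{proposition}\label{prop:ample}
The divisor $K_B$ is ample. Hence $X_\eta$ is a canonical surface.
\end{proposition}

\begin{proof}
We use the Nakai criterion. We have $K_B^2>0$ and $K_B\cdot F_a=1$. If $C$ is the strict transform of some $E_p$, then $K_{S_\eta}\cdot C\ge-1$ and $B\cdot C\ge3$. So $K_B\cdot C>0$.

Let $C$ be non-exceptional, fix $\chi\neq0$, and write $B=W_\chi+B'$. We have $K_{S_\eta}\cdot C\ge-3H\cdot C$ and $(K_{S_\eta}+C)\cdot C\ge-2$. Since $B'$ is reduced, these give $(K_{S_\eta}+\frac12B')\cdot C\ge-3H\cdot C$, whether or not $C\subset B'$. Hence $K_B\cdot C\ge(\frac12M-3)H\cdot C>0$.
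\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Fix $\eta=[v]\in Y$. Write $X=X_\eta$, $S'=S_\eta$, $z=z_v$ and $b=b_\eta$, and let $\phi\colon X\to\PP^2$ be the natural morphism.

\subsection{The vanishing of non-invariant deformations}

\begin{theorem}\label{thm:invariant}
The group $G$ acts trivially on $T^1_X$.
\end{theorem}

We fix $\chi\ne0$, put $L=L_\chi$, and show that the $\chi$-parts of the outer terms of the exact sequence
\begin{equation}\label{eq:T1}
\Ext^1(\mathbb L_{X/\PP^2},\cO_X)\to T^1_X\to H^1(X,\phi^*T_{\PP^2})
\end{equation}
vanish.

\begin{lemma}\label{lem:H1}
$H^1(S',T_{\PP^2}\otimes L^{-1})=0$.
\end{lemma}

\begin{proof}
By the exact sequence $0\to T_{\PP^2}\to\cO(2)^{\oplus3}\to\cO(3)\to0$, it suffices to show that $H^0(3H-L)$ and $H^1(2H-L)$ vanish. The first does because $L\cdot H>3$. For the second, write
\[
L-2H\equiv\tfrac12(W_\chi-4H)+\tfrac12(B_\chi-W_\chi).
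\]
The first summand is nef and big. The second is a klt boundary, since $(S',\frac12B)$ is klt by Proposition \ref{prop:sing}. The Kawamata--Viehweg vanishing theorem and Serre duality complete the proof.
\end{proof}

Call a piece \emph{even} if $\chi$ vanishes on its colour. A non-exceptional component $C$ of an even piece is not contained in $B_\chi$. Hence
\begin{equation}\label{eq:negative}
L\cdot C\ge\tfrac12W_\chi\cdot C\ge\tfrac12M\,H\cdot C>n_0H\cdot C .
\end{equation}

For $T=S'$, $S$ or $\PP^2$, the morphism $X\to T$ is a generically \'etale local complete intersection. So $\mathbb L_{X/T}$ is locally given by a square matrix with nonzero determinant. Put $\cT_{X/T}=\mathcal Ext^1(\mathbb L_{X/T},\cO_X)$. The first term of \eqref{eq:T1} is $H^0(\cT_{X/\PP^2})$, and the transitivity triangles give a filtration
\[
\cT_{X/S'}\subset\cT_{X/S}\subset\cT_{X/\PP^2}.
\]
After pushing forward to $S'$, the $\chi$-parts of the graded pieces are, in this order,
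\begin{equation}\label{eq:graded}
\bigoplus_{B_i\text{ even}}\cO_{B_i}(B_i)\otimes L^{-1},\qquad
\cO_E(1)\otimes L^{-1},\qquad
\bigoplus_{p\in\Xi}\cO_{E_p}(1)\otimes L^{-1}.
\end{equation}
Here $\cO_E(1)$ is a line bundle of degree one on the fibres of $E\to Z_\eta$, and $\cO_{E_p}(1)$ is pulled back from $S$.

We describe these sheaves in coordinates. Let $T=S$ or $\PP^2$, and suppose that $S'$ is locally a hypersurface $h=0$ in $T\times\mathbb A^1_t$. Then $X$ is given by $h=0$ and $w_i^2=b_i$. A $\chi$-eigensection of $\cT_{X/T}$ is locally represented by a perturbation
\[
h+\epsilon\alpha,\qquad b_i+\epsilon\beta_i\quad(B_i\text{ even}),
\]
where $\alpha$ and the $\beta_i$ are sections of $L^{-1}$. Its image in $\cT_{S'/T}\otimes L^{-1}$ is $\alpha$ modulo $\partial_th$.

Suppose that an even piece $B_i$ lies over a curve $F=0$ in $T$, and write $F=p_1b_i+p_2h$. The perturbation moves $F$ by
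\[
p_1\beta_i+p_2\alpha .
\]
At a general point of a non-exceptional component of $B_i$, this is the normal displacement of the curve, so it is independent of the choices. On such a component these expressions therefore patch to a regular section of $\cO(F)\otimes L^{-1}$, which we call the \emph{displacement}. The curves $F=0$ used below have degree at most $n_0$ in the plane. By \eqref{eq:negative}, the displacement of a global section vanishes.

\begin{lemma}\label{lem:H0}
The $\chi$-part of $H^0(\cT_{X/\PP^2})$ is zero.
\end{lemma}

\begin{proof}
Let $\xi$ be a $\chi$-eigensection. We show that its images in the three sheaves \eqref{eq:graded} vanish, starting with the last.

\smallskip\noindent\emph{Step 1: the marked points.}
Let $\ell$ be a line with $\chi(g(\ell))=0$. Its strict transform avoids the points over $(\infty,0)$, so the description above applies along it with $T=\PP^2$. Let $p\in\ell$ be marked, and choose local coordinates at $p$ with $\ell=\{y=0\}$. Then $h=y-tx$, $b_i=t$ and $F=y=xb_i+h$. The displacement is $x\beta_i+\alpha$. So the image $\xi_p$ of $\xi$ in $\cO_{E_p}(1)\otimes L^{-1}$ vanishes at the point where $\ell$ meets $E_p$.

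Let $k_0$ and $k_1$ be the numbers of lines through $p$ on whose colour $\chi$ is $0$ and $1$. On the strict transform of $E_p$, the section $\xi_p$ has at least $k_0$ zeros, and its line bundle has degree at most $1-\lceil k_1/2\rceil$. Since $k_0+k_1\ge3$, it vanishes there.

The total transform of $E_p$ has a further component only if $p=o_2$ and $z(\infty)=0$. That component is $F_\infty$. It has multiplicity one and meets the strict transform, and the line bundle has degree at most $0$ on it. So $\xi_p=0$ in all cases, and $\xi$ is a section of $\cT_{X/S}$.

\smallskip\noindent\emph{Step 2: the triple points.}
Let $\xi_E$ be the image of $\xi$ in $\cO_E(1)\otimes L^{-1}$. If $\chi(\delta)=1$, then $L$ has degree $2$ on the fibres of $E$, so $\xi_E=0$.

Suppose $\chi(\delta)=0$. Then $L$ is trivial along $E$, and $\Gamma_\eta$ and $D_\eta$ are even. Take $T=S$. In the chart $h=ty-z$ we have $\xi_E=\alpha_0+\alpha_1t$ with $\alpha_0,\alpha_1\in\cO_{Z_\eta}$. In the other chart, the equation is $h'=y-uz$ and $\xi_E=\alpha_0u+\alpha_1$.

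For $\Gamma_\eta=\{u=0\}$ we have $F=y=zu+h'$. Its displacement vanishes, and reducing modulo $z$ gives $\alpha_1=0$.

For $D_\eta$ we have
\[
F=z^3+y^3b=y^3(t^3+b)-(t^2y^2+tyz+z^2)\,h .
\]
So the displacement is $y^2(y\beta-3t^2\alpha)$. Near $E$, the curve $D_\eta$ is reduced and has no exceptional component, and $y$ is a nonzerodivisor on it. Hence $y\beta=3t^2\alpha$ on $D_\eta$. Setting $y=0$ gives $t^2\alpha_0=0$ in $\cO_{Z_\eta}[t]/(t^3+b(x,0))$. This ring is free over $\cO_{Z_\eta}$ with basis $1,t,t^2$, so $\alpha_0=0$. Thus $\xi_E=0$.

\smallskip\noindent\emph{Step 3: the branch curves.}
Now $\xi$ is a collection of sections of $\cO_{B_i}(B_i)\otimes L^{-1}$ on the even pieces. By \eqref{eq:negative} they vanish on the non-exceptional components. The exceptional components of a piece are disjoint from each other, and there are two kinds.

On $F_a\subset B_\ell$, the line bundle has degree at most $0$, and $F_a$ meets the rest of $B_\ell$. On $E_p\subset D_\eta$, it has degree at most $D_\eta\cdot E_p$, and the rest of $D_\eta$ meets $E_p$ in a scheme of length $D_\eta\cdot E_p+1$. In both cases the section vanishes.
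\end{proof}

Lemmas \ref{lem:H1} and \ref{lem:H0} prove Theorem \ref{thm:invariant}.

\subsection{The invariant deformations}

\begin{theorem}\label{thm:universal}
The family $\cX\to Y$ induces the universal deformation of $X$ at $\eta$.
\end{theorem}

\begin{proof}
The group $G$ acts on the base ring of the universal deformation. By Theorem \ref{thm:invariant} it acts trivially on the cotangent space, and hence on the ring. So every deformation $X_A$ is $G$-equivariant. By (C3), it amounts to a deformation $S'_A$ of $S'$ together with deformations of the pieces. We show that these come from an $A$-point of $Y$.

Since $H^1(\cO_{S'})=H^2(\cO_{S'})=0$, every line bundle extends uniquely to $S'_A$. Its sections extend if its $H^1$ vanishes. Since $R\rho_*\cO_{S'}=\cO_S$, the deformation $S'_A$ blows down to a deformation $S_A$ of $S$, with $\rho_*\cO_{S'_A}=\cO_{S_A}$ \cite{Wah}. In turn, $S_A$ is the blowup of $\PP^2_A$ along sections lifting $\Xi$; see \cite[Section 3]{Vak}.

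The class of each deformed $B_\ell$ is pulled back from $S_A$. So this divisor comes from a line in $\PP^2_A$ through the appropriate sections. By rigidity, we may assume that all these points and lines are constant. In particular $S_A=S\times\Spec A$.

As $H^1(\cO(E))=0$, the divisor $E$ extends to a divisor $E_A$. Let $\Gamma_A$ and $D_A$ be the deformations of $\Gamma_\eta$ and $D_\eta$. Comparing classes, we see that $\Gamma_A+E_A$ is the pullback of a line $y=\epsilon$, with $\epsilon$ in the maximal ideal of $A$. Likewise $D_A+3E_A+\sum_{\sigma\in\Sigma_0}E_\sigma$ is the pullback of a divisor of bidegree $(e,m+3)$ through $\Sigma_0$. By Proposition \ref{prop:curves}, its equation is $s_f$ for some $f\in U\otimes A$.

The exact sequence $0\to\cO_Q(d,-1)\to I_{Z_\eta}(d,0)\to\cO_\Gamma\to0$ shows that $H^1(S',\cO(d,0)(-E))=0$. So $z$ lifts to some $z_A\in P_d\otimes A$ whose pullback vanishes on $E_A$. The functions $y-\epsilon$ and $z_A$ generate $\cO(-E_A)$, because they do so on the closed fibre. This gives a morphism from $S'_A$ to the blowup of $S_A$ in the ideal $I=(y-\epsilon,z_A)$. It is an isomorphism, since it is one on the closed fibre and both sides are flat over $A$. Therefore
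\[
s_f=f+y^3b_f\in I^3 .
\]
Differentiating twice with respect to $y$ and setting $y=\epsilon$, we get
\[
\epsilon\,\big(6b_f+6\epsilon\,\partial_yb_f+\epsilon^2\partial_y^2b_f\big)(x,\epsilon)\equiv0\pmod{z_A}.
\]
By Proposition \ref{prop:curves}(4), the second factor is a unit at some point of $\{z_A=0\}$. This scheme is flat over $A$, so $\epsilon=0$.

Setting $y=0$ now shows that $z_A^3$ divides $f$. Both are sections of $\cO(e)$, so they differ by a unit of $A$. By Lemma \ref{lem:cubes}(3), $z_A$ defines an $A$-point of $Y$. The surface $S'_A$ and its pieces are those of our family at this point. Hence every deformation of $X$ is induced from $Y$.

Next suppose that a tangent vector of $Y$ at $\eta$ induces a trivial deformation. As $X$ has no infinitesimal automorphisms, the trivialization is $G$-equivariant. It descends to $S'_A$, and then to an infinitesimal automorphism of $\PP^2$ fixing $\Xi$. This must be the identity. So $C_\eta$ does not move, nor does $[z^3]$, and the tangent vector is zero.

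The map from the universal deformation ring to $\widehat\cO_{Y,\eta}$ is thus surjective. It is also injective, since every Artin quotient of the former ring factors through it.
\end{proof}

\subsection{Isomorphisms between the fibres}

\begin{theorem}\label{thm:isom}
If $\tau\colon X_\eta\to X_{\eta'}$ is an isomorphism, then $\eta=\eta'$ and $\tau\in G$.
\end{theorem}

\begin{proof}
Let $\phi'\colon X\to\PP^2$ be the composite of $\tau$ with the natural morphism of $X_{\eta'}$. Put $h=\phi^*H$ and $h'=\phi'^*H$. By \eqref{eq:KB} and \eqref{eq:numerics},
\[
h^2=h'^2=|G|,\qquad K_X\cdot h=K_X\cdot h'=|G|\kappa,\qquad K_X^2\ge\tfrac12|G|\kappa^2 .
\]
The Hodge index theorem gives $(h+h')^2\le8|G|$, that is, $h\cdot h'\le3|G|$.

Let $C\to\PP^1$ be the restriction of $\phi$ over a general line. It is a connected $G$-cover. Let $t$ be the restriction to $C$ of a ratio of two coordinates of $\phi'$. It has degree at most $3|G|$. By Castelnuovo's inequality, the field $\kk(\PP^1)(t)$ has genus at most $3|G|^2$. If $t$ is not $G$-invariant, this field contains a quadratic extension of $\kk(\PP^1)$, branched at $B_\chi\cdot H\ge M$ points for some $\chi\neq0$. This is impossible for large $M$.

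Hence $\phi'$ is $G$-invariant. It follows that $\tau G\tau^{-1}=G$, and that $\tau$ descends to an isomorphism $S_\eta\to S_{\eta'}$ respecting the branch divisors.

This isomorphism preserves the class
\[
3K_B+\kappa K_{S_\eta}=\sum_{p\in\Xi}(\kappa-3a_p)E_p+(\kappa-3)E .
\]
By \eqref{eq:numerics}, the right hand side is effective and its support is the whole exceptional locus. The pullback $H'$ of $H$ from $S_{\eta'}$ is nef, and it has degree zero on this class. So $H'$ is trivial on every exceptional curve of $S_\eta$, and therefore $H'=H$.

Thus $\tau$ descends to a projective transformation, which carries the plane branch curve of $X_\eta$ to that of $X_{\eta'}$. On either curve, the points of multiplicity at least $M$ are exactly the ten points of Proposition \ref{prop:lines}(5). So the transformation is the identity. Hence $C_\eta=C_{\eta'}$, which gives $\eta=\eta'$, and $\tau$ lies in the Galois group $G$.
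\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Propositions \ref{prop:sing} and \ref{prop:ample}, $\cX\to Y$ is a family of canonical surfaces, with smooth fibres over $Y_0$. The fibrewise action of $G$ gives a morphism $Y\times BG\to\cM$. It is \'etale by Theorem \ref{thm:universal}. By Theorem \ref{thm:isom}, it is injective on isomorphism classes and bijective on automorphism groups. So it is an open immersion into $\cM$, and hence into $\overline{\cM}$. Its source is proper and $\overline{\cM}$ is separated, so its image is also closed.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:kapranov}]
By descending induction, let $X_i$ be a smooth fibre of the family given by Theorem \ref{thm:main} for $Y=X_{i+1}$. The Kuranishi space of $X_i$ is a germ of $X_{i+1}$. If $\dim X_r>0$, all these germs have positive dimension.
\end{proof}

\subsection{The remaining questions}
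The hypothesis $\dim Y\le2$ is used in Section \ref{sec:curves}. Over a base of dimension three, one expects some curve $C_\eta$ to be singular at a node of $\cA$, and the cover then has a non-canonical singularity. We do not know whether every projective scheme over $\kk$ is a component of the moduli space of surfaces.

In Corollary \ref{cor:kapranov} the surface $X_0$ depends on $r$. So no bound on the number of steps holds for all surfaces. We do not know whether there is a single surface none of whose iterated moduli spaces is rigid.

\end{document}
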